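\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}

\title[Uniqueness of positive solutions]{Uniqueness of all positive solutions to fractional nonlinear elliptic equations with harmonic potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

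\begin{abstract}
We show that the equation
$$
(-\Delta)^s u+\left(\omega+|x|^2\right)u=|u|^{p-2}u \quad\mbox{in } \R^n
$$
has exactly one positive solution of finite energy whenever $n\geq1$, $0<s<1$, $2<p<\frac{2n}{(n-2s)^+}$ and $-\omega$ lies below the spectrum of $(-\Delta)^s+|x|^2$. This solution is nondegenerate. No minimality or Morse index assumption is made. At the critical exponent there is at most one positive solution, and for $p\leq 2+4s/n$ the mass is strictly increasing in $\omega$. The proof covers a class of radial potentials that contains $|x|^\gamma$ for every $\gamma>0$ and the zero potential. In particular, every positive $H^s$ solution of $(-\Delta)^su+u=u^{p-1}$ is a translate of the ground state, in all dimensions and for all subcritical $p$.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines all positive solutions of the fractional nonlinear elliptic equation
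\begin{align}\label{equ}
(-\Delta)^s u+\left(\omega+V(x)\right)u=|u|^{p-2}u \quad\mbox{in } \R^n,
\end{align}
the model case being the harmonic potential $V(x)=|x|^2$. Here $n\geq1$, $0<s<1$, and $p$ is a real number with $2<p\leq 2_s^*:=\frac{2n}{(n-2s)^+}$. The potential $V=V(r)$, $r=|x|$, belongs to $C([0,\infty))\cap C^1((0,\infty))$ and satisfies
\begin{align}\label{V}\tag{V}
V(0)=0,\qquad 0\leq rV'(r)\leq C(1+V(r)),\qquad 2sV(r)+rV'(r)\ \mbox{ is nondecreasing}.
\end{align}
Examples are $V=|x|^\gamma$ with $\gamma>0$, positive combinations of these, and $V\equiv0$. We take $\omega>-\lambda_{1,s}$, where
$$
\lambda_{1,s}:=\inf\left\{\langle((-\Delta)^s+V)w,w\rangle : w\in\Sigma_s,\ \|w\|_2=1\right\},\qquad \Sigma_s:=H^s(\R^n)\cap L^2(\R^n;V\,dx).
$$
A \emph{positive solution} is a weak solution $u\in\Sigma_s$ with $u>0$ a.e. Its linearized operator is
$$
\cL_+:=(-\Delta)^s+\omega+V-(p-1)u^{p-2},
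$$
understood as a quadratic form on $\Sigma_s$. Solutions of \eqref{equ} are the profiles of the standing waves $e^{-\mathrm{i}\omega t}u(x)$ of the equation $\mathrm{i}\partial_t\psi+(-\Delta)^s\psi+V\psi=|\psi|^{p-2}\psi$.

When $s=1$ and $V=|x|^2$, positive solutions are unique by ODE methods \cite{HO1,HO2}. For $0<s<1$ and trapping potentials, Stanislavova and Stefanov \cite{SS} constructed energy minimizers of prescribed mass for $p<2+4s/n$ and studied their nondegeneracy. They left two problems open: uniqueness among minimizers, and uniqueness among solutions of the equation, which they noted to be harder. Gou \cite{G} obtained the uniqueness of ground states for $V=|x|^2$ and $p<2_s^*$. Ground states with potentials are also treated by Hajaiej and Song \cite{HS1,HS2}. These results do not exclude positive solutions of higher action.

The same gap exists for $V\equiv0$. Frank and Lenzmann \cite{FL} and Frank, Lenzmann and Silvestre \cite{FLS} proved uniqueness and nondegeneracy of ground states, which in \cite{FLS} are the positive solutions of Morse index one. To our knowledge, uniqueness among all positive solutions was known only for $n=1$ and restricted exponents. Amick and Toland \cite{AT} treated $s=1/2$, $p=3$, and Fall and Weth \cite{FW} treated $s>1/6$, $p=3$. Very recently Jiang, Zeng and Zhou \cite{JZZ}, whose method also allows other nonlinearities, reached $p\leq 2/(1-s)$ for $s\geq1/3$ (with $p<4$ if $s=1/2$), and smaller ranges for $1/5\leq s<1/3$.

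Our main result has none of these restrictions.

\begin{thm}\label{thm1}
Let $n\geq1$, $0<s<1$, $\omega>-\lambda_{1,s}$ and $2<p\leq2_s^*$, $p<\infty$. Let $V=|x|^2$, or more generally let $V$ satisfy \eqref{V}. If $V\equiv0$, identify solutions that differ by a translation.
\begin{itemize}
\item[(i)] Equation \eqref{equ} has exactly one positive solution if $p<2_s^*$, and at most one if $p=2_s^*$.
\item[(ii)] This solution $u$ is radial and strictly decreasing, and $\cL_+$ has Morse index one. The kernel of $\cL_+$ is trivial if $V\not\equiv0$, and is spanned by $\partial_1u,\dots,\partial_nu$ if $V\equiv0$.
\end{itemize}
\end{thm}

For $p<2_s^*$ denote this solution by $u_\omega$. The same method gives uniqueness at prescribed mass.

\begin{thm}\label{thm2}
Let $n\geq1$, $0<s<1$, $2<p\leq2+4s/n$, and let $V\not\equiv0$ satisfy \eqref{V}. Then $\omega\mapsto u_\omega$ is of class $C^1$ from $(-\lambda_{1,s},\infty)$ to $\Sigma_s$, and
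$$
\frac{d}{d\omega}\|u_\omega\|_2^2>0.
$$
If moreover $V(r)\to\infty$ as $r\to\infty$, then for each $c>0$ there is at most one pair $(\omega,u)\in\R\times\Sigma_s$ such that $u$ is a positive solution of \eqref{equ} with $\|u\|_2^2=c$.
\end{thm}

The scheme of \cite{FL,FLS}, followed in \cite{G}, rests on an oscillation theorem for the second radial eigenfunction, so the Morse index has to be known in advance. We compute the index instead. Write radial perturbations of $u$ as $ug$, and consider the cone of those $g$ for which
$$
r\longmapsto \int_{B_r}ug\,dx\Big/\int_{B_r}u\,dx\quad\mbox{is nonincreasing}.
$$
We show that the \emph{second} radial eigenvalue of the weighted linearized problem obeys a Perron--Frobenius principle with respect to this cone. We then prove that $x\cdot\nabla u/u$ lies in the cone, and the dilation identity turns this function into a strict supersolution. Consequently every positive solution attracts a normalized fixed point iteration, and uniqueness follows by connectedness. Neither an extension to $\R^{n+1}_+$ nor a continuation in $s$ is needed.

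Several tools are borrowed. The ground state representation is that of \cite{FS}, and the dilation identity is also central in \cite{FL,FLS}. Identity \eqref{helmert} is a weighted form of the classical isometry associated with the Ces\`aro operator \cite{BHS}, and Lemma \ref{split} is modeled on the Beurling--Deny criterion. We use moving planes for weak solutions in the spirit of \cite{JW}, and Picone's identity in the spirit of \cite{BF}. For $V\equiv0$, nondegeneracy in nonradial directions is known \cite{FLS,FW}. The iteration is a variant of Petviashvili's, whose local convergence was related to the linearized spectrum in \cite{PS}.

\begin{rem}
Ground states are positive up to a constant phase, so Theorem \ref{thm1} contains the main theorem of \cite{G}, which is not used in the proof. For $V\equiv0$ it shows that every positive solution is a ground state. This answers the question of Frank discussed in \cite{JZZ}.
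\end{rem}

\begin{rem}
An energy minimizer of prescribed mass is also a positive solution up to a constant phase. Theorems \ref{thm1} and \ref{thm2} therefore settle both problems of \cite{SS} for trapping potentials satisfying \eqref{V}. For earlier work on mass monotonicity and uniqueness of normalized ground states, see \cite{HS3}.
\end{rem}

\begin{notation}
Functions are real-valued, $t_\pm:=\max\{\pm t,0\}$, $B_r:=\{|x|<r\}$ and $q:=p-1$. Radial functions are also regarded as functions of $r$. Let $K(x,y):=c_{n,s}|x-y|^{-n-2s}$ be the kernel of $(-\Delta)^s$; the value of $c_{n,s}>0$ plays no role. Put
$$
[v,w]:=\frac12\iint K(x,y)(v(x)-v(y))(w(x)-w(y))\,dxdy,\qquad (v,w):=[v,w]+\int(\omega+V)vw\,dx.
$$
As $\omega>-\lambda_{1,s}$, the norm $\|w\|:=(w,w)^{1/2}$ is equivalent to the natural norm of $\Sigma_s$, and $H:=(-\Delta)^s+\omega+V$ is an isomorphism from $\Sigma_s$ onto its dual. For a bilinear form such as $\cE$ we write $\cE(g):=\cE(g,g)$.
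\end{notation}

\section{Proof of Theorem \ref{thm1}}

The assumptions of Theorem \ref{thm1} are in force throughout this section. We begin with some elementary facts. By \eqref{V}, we have $1+V(e^tr)\leq e^{Ct}(1+V(r))$ for $t\geq0$, so $\Sigma_s$ is invariant under dilations and rigid motions.

If $0\leq a\in L^{p/(p-2)}$, then the form $\int aw^2$ is compact on $\Sigma_s$, and for each $\eps>0$ there are $R,C>0$ with
\begin{align}\label{ehrling}
\int aw^2\,dx\leq\eps\|w\|^2+C\|w\|_{L^1(B_R)}^2,\qquad w\in\Sigma_s.
\end{align}
To see this, approximate $a$ by bounded functions of compact support and use the Sobolev and Rellich theorems.

The function $(\alpha,\beta)\mapsto\alpha^2/\beta$ is Lipschitz on each cone $\{|\alpha|\leq C\beta\}$. Hence
\begin{align}\label{quot}
v\in\Sigma_s,\quad 0<w\in H^s,\quad |v|\leq Cw\qquad\Longrightarrow\qquad v^2/w\in\Sigma_s.
\end{align}
We also use Picone's identity
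\begin{align}\label{picone}
(\alpha-\beta)^2-(a-b)\Big(\frac{\alpha^2}a-\frac{\beta^2}b\Big)=ab\Big(\frac\alpha a-\frac\beta b\Big)^2,\qquad a,b>0.
\end{align}

Let $\Pi$ be an open half-space, let $\sigma$ be the reflection in $\partial\Pi$, and put $w^\sigma:=w\circ\sigma$. Call $w$ \emph{odd} if $w^\sigma=-w$. For odd $v,w\in H^s$,
$$
\cB(v,w):=\frac12[v,w]=\frac12\iint_{\Pi\times\Pi}\widetilde K(x,y)(v(x)-v(y))(w(x)-w(y))\,dxdy+\int_\Pi k_\Pi vw\,dx,
$$
where $\widetilde K(x,y):=K(x,y)-K(x,\sigma y)>0$ and $k_\Pi(x):=2\int_\Pi K(x,\sigma y)\,dy$. In the arguments of $\cB$, functions given on $\Pi$ are extended oddly. For $w>0$ on $\Pi$ set
$$
\cR(w,\varphi):=\frac12\iint_{\Pi\times\Pi}\widetilde K(x,y)w(x)w(y)\Big(\frac{\varphi(x)}{w(x)}-\frac{\varphi(y)}{w(y)}\Big)^2dxdy.
$$
If $v\in H^s$ is odd and nonnegative in $\Pi$, then \eqref{picone} gives
\begin{align}\label{picone2}
\cB(\varphi)-\cB\Big(v,\frac{\varphi^2}{v+\eps}\Big)\geq\cR(v+\eps,\varphi),\qquad \varphi\in C_c^\infty(\Pi),\ \eps>0.
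\end{align}

\begin{lem}\label{mp}
\begin{itemize}
\item[(i)] Let $v\geq0$ be measurable on $\Pi$, with $\sup_{\eps>0}\cR(v+\eps,\varphi)<\infty$ for all $\varphi\in C_c^\infty(\Pi)$. Then $v=0$ a.e.\ or $v>0$ a.e.
\item[(ii)] Let $0\leq f\in L^{p/q}$, $f\not\equiv0$, and $w:=H^{-1}f$. Then $w>0$ a.e.
\item[(iii)] In the situation of {\rm(ii)}, assume $V^\sigma\leq V$ in $\Pi$, and put $v:=w^\sigma-w$ and $\psi_0:=v_-1_\Pi$. Then
\begin{align}\label{weakmp}
\|\psi_0\|^2\leq\int_\Pi(f-f^\sigma)\psi_0\,dx.
\end{align}
If $f^\sigma\geq f$ in $\Pi$, then either $v>0$ a.e.\ in $\Pi$, or $v\equiv0$ and $V^\sigma\equiv V$.
\item[(iv)] If $f$ in {\rm(ii)} is radial and nonincreasing, then so is $w$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Where $\varphi(x)=\varphi(y)=1$, the integrand of $\cR(v+\eps,\varphi)$ equals
$$
\widetilde K(x,y)\frac{(v(x)-v(y))^2}{(v(x)+\eps)(v(y)+\eps)}.
$$
This tends to infinity as $\eps\to0$ if $v(x)=0<v(y)$. Apply Fatou's lemma.

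(ii) Since $0\leq(w,w_-)\leq-\|w_-\|^2$, we have $w\geq0$. Both \eqref{picone2} and (i) remain valid with $\R^n$, $K$, $[\cdot,\cdot]$ in place of $\Pi$, $\widetilde K$, $\cB$. As $Hw\geq0$, the left side of \eqref{picone2} is then at most $[\varphi,\varphi]+\int|\omega+V|\varphi^2$. Thus $w>0$ a.e.

(iii) Testing $Hw=f$ with an odd $\psi\in\Sigma_s$ gives
\begin{align}\label{refl}
\cB(v,\psi)+\int_\Pi(\omega+V)v\psi\,dx=\int_\Pi\big(f^\sigma-f+(V-V^\sigma)w^\sigma\big)\psi\,dx.
\end{align}
Take $\psi=\psi_0-\psi_0^\sigma$. The formula for $\cB$ shows that $\psi\in\Sigma_s$, that $\cB(v,\psi)\leq-\cB(\psi)$, and that
$$
\cB(\psi)=[\psi_0,\psi_0]+\iint_{\Pi\times\Pi}K(x,\sigma y)\psi_0(x)\psi_0(y)\,dxdy\geq[\psi_0,\psi_0].
$$
This proves \eqref{weakmp}. If $f^\sigma\geq f$ in $\Pi$, it follows that $v\geq0$ in $\Pi$. Then \eqref{picone2} and \eqref{refl} give $\cR(v+\eps,\varphi)\leq\cB(\varphi)+\int_\Pi|\omega+V|\varphi^2$, and (i) applies. If $v\equiv0$, then \eqref{refl} forces $V^\sigma\equiv V$.

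(iv) By (iii), $w^\sigma\geq w$ a.e.\ in $\Pi$ whenever $0\notin\Pi$. By Fubini's theorem, $w(y)\geq w(x)$ for almost every pair with $|y|<|x|$, which is the claim.
\end{proof}

\begin{lem}\label{symmetry}
Every positive solution $u$ of \eqref{equ} is radial and strictly decreasing, after a translation if $V\equiv0$.
\end{lem}

\begin{proof}
Fix a unit vector $e$. Let $I:=[0,\infty)$ if $V\not\equiv0$, and $I:=\R$ if $V\equiv0$. For $\tau\in I$ let $\Pi_\tau:=\{x\cdot e>\tau\}$, let $v_\tau:=u^\sigma-u$ for the corresponding reflection, and let $D_\tau:=\{x\in\Pi_\tau:v_\tau(x)<0\}$. By \eqref{weakmp} with $f=u^q$,
$$
\|\psi_0\|^2\leq q\int_{D_\tau}u^{p-2}\psi_0^2\,dx\leq C\|u\|_{L^p(D_\tau)}^{p-2}\|\psi_0\|^2.
$$
Thus there is $\delta>0$ such that $\int_{D_\tau}u^p<\delta$ implies $|D_\tau|=0$. This applies to all large $\tau$. Let
$$
\tau_0:=\inf\{\tau\in I:|D_{\tau'}|=0\mbox{ for all }\tau'\geq\tau\}.
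$$
It is finite, because $|D_\tau|=0$ implies $\int_{\Pi_\tau}u^2\leq\frac12\|u\|_2^2$. Since $v_\tau$ is continuous in $\tau$ with values in $L^2$, also $|D_{\tau_0}|=0$. By Lemma \ref{mp}(iii), for each $\tau\geq\tau_0$ either $v_\tau>0$ a.e.\ in $\Pi_\tau$, or $v_\tau\equiv0$ and $V^\sigma\equiv V$. If the first alternative holds at $\tau_0$, then $\int_{D_\tau}u^p\to0$ as $\tau\to\tau_0$, so $\tau_0$ must be an endpoint of $I$.

If $V\not\equiv0$, the second alternative is impossible for $\tau>0$, since it would make $V$ periodic in the direction $e$. Hence $\tau_0=0$. If $V\equiv0$, then $v_{\tau_0}\equiv0$, and no other $v_\tau$ vanishes identically, since $u\in L^2$ is not periodic. After a translation $u$ is even in each coordinate, and then $\tau_0=-\tau_0=0$ for every $e$.

In both cases $v_\tau>0$ a.e.\ in $\Pi_\tau$ for all $e$ and all $\tau>0$. Therefore $u(y)>u(x)$ for almost every pair with $|y|<|x|$.
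\end{proof}

From here until the end of Lemma \ref{nondeg}, $u$ is an arbitrary positive solution, centered as in Lemma \ref{symmetry}. Set
$$
W(r):=2s(\omega+V(r))+rV'(r),\qquad \kappa:=2s-\frac{n(p-2)}p.
$$
Then $W$ is nondecreasing and $|W|\leq C(1+V)$. Also $\kappa\geq0$, with equality only for $p=2_s^*$. Since $(r^{2s}(\omega+V))'=r^{2s-1}W$, the function $W$ is constant only if $V\equiv0$, in which case $W=2s\omega>0$.

\begin{lem}\label{dilation}
The function $\zeta:=x\cdot\nabla u$ belongs to $\Sigma_s$, and
\begin{align}\label{Lzeta}
\cL_+\zeta=2su^q-Wu.
\end{align}
In particular, $u$ is locally absolutely continuous on $(0,\infty)$.
\end{lem}

\begin{proof}
For $0<t\leq1$ put $u_t(x):=u(e^tx)\leq u(x)$ and $\zeta_t:=(u_t-u)/t$. Scaling the equation gives $H\zeta_t=c_t\zeta_t+\rho_t$, where
$$
c_t:=\frac{u^q-u_t^q}{u-u_t},\qquad \rho_t:=\frac{e^{2st}-1}t\,u_t^q-\frac{e^{2st}(\omega+V(e^tr))-(\omega+V(r))}t\,u_t.
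$$
We have $0\leq c_t\leq qu^{p-2}$ and $|\rho_t|\leq C(u^q+(1+V)u)$. Hence $\|\zeta_t\|^2\leq q\int u^{p-2}\zeta_t^2+C\|\zeta_t\|$. Moreover,
$$
\|\zeta_t\|_{L^1(B_R)}=\frac1t\Big(\int_{B_R}u\,dx-e^{-nt}\int_{B_{e^tR}}u\,dx\Big)\leq n\int_{B_R}u\,dx.
$$
By \eqref{ehrling}, $\zeta_t$ is bounded in $\Sigma_s$. As $t\to0$ it converges to $\zeta$ in distributions, hence weakly in $\Sigma_s$. Dominated convergence for $c_t$ and $\rho_t$ yields \eqref{Lzeta}.
\end{proof}

We now divide by $u$. Introduce the measures $dm:=u\,dx$ and $d\mu:=u^p\,dx$, the space
$$
\cD:=\{\varphi/u:\varphi\in\Sigma_s\mbox{ radial}\},
$$
and the forms
\begin{align*}
\cE(f,g)&:=\frac12\iint K(x,y)(f(x)-f(y))(g(x)-g(y))\,dm(x)dm(y),\\
\Gamma(f,g)&:=\int fg\,d\mu-\frac1{\mu(\R^n)}\int f\,d\mu\int g\,d\mu,\qquad\qquad \cQ:=\cE-(p-2)\Gamma.
\end{align*}
The space $\cD$ contains the constants. It is contained in $L^2(\mu)$ and, since $u\geq u(R)$ in $B_R$, in $L^2(B_R,m)$ for every $R$.

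\begin{lem}\label{gsr}
For $g\in\cD$,
\begin{align}\label{gs}
\cE(g)=\|ug\|^2-\int g^2\,d\mu.
\end{align}
Conversely, if $g$ is radial, $ug\in L^1_{loc}(\R^n)$ and $\cE(g)<\infty$, then $g\in\cD$.
\end{lem}

\begin{proof}
Let $g\in\cD$ and $\varphi:=ug$. If $g$ is bounded, test \eqref{equ} with $\varphi^2/u$, which is allowed by \eqref{quot}, and use \eqref{picone}. In general let $g_k:=\max\{-k,\min\{g,k\}\}$. The functions $\eta_k:=(\pm\varphi-ku)_+$ satisfy
$$
\|\eta_k\|^2\leq(\pm\varphi-ku,\eta_k)\leq(\pm\varphi,\eta_k).
$$
Thus they are bounded in $\Sigma_s$. They tend to zero a.e., hence weakly, hence strongly by the same inequality. So $ug_k\to\varphi$ in $\Sigma_s$. Also $\cE(g_k)\to\cE(g)$ by monotone convergence, and \eqref{gs} follows.

For the converse, we have $|ug_k|\leq ku$ and
$$
|(ug_k)(x)-(ug_k)(y)|\leq\sqrt{u(x)u(y)}\,|g(x)-g(y)|+k|u(x)-u(y)|.
$$
Hence $g_k\in\cD$. By \eqref{gs} and \eqref{ehrling}, $\|ug_k\|^2\leq2\cE(g)+C\|ug\|_{L^1(B_R)}^2$. Let $k\to\infty$.
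\end{proof}

Define $\theta:=-ru'/u\geq0$, which lies in $\cD$ by Lemma \ref{dilation}. Integration by parts gives
\begin{align}\label{parts}
\int_{B_r}\theta u^\alpha\,dx=\frac n\alpha\Big(\int_{B_r}u^\alpha\,dx-|B_r|u(r)^\alpha\Big),\qquad \alpha\in\{1,2,p\}.
\end{align}
There is no boundary term at the origin, because $|B_r|u(r)^\alpha\leq\int_{B_r}u^\alpha$. In particular, the mean of $\theta$ with respect to $\mu$ is $n/p$. By \eqref{gs}, identity \eqref{Lzeta} therefore becomes
\begin{align}\label{key}
\cQ(-\theta,g)=\int Sgu^2\,dx\quad\mbox{for all }g\in\cD,\qquad S:=\kappa u^{p-2}-W.
\end{align}
The choice $g=1$ gives the Pohozaev identity
\begin{align}\label{poh}
\int Su^2\,dx=0.
\end{align}
It shows that $p<2_s^*$ if $V\equiv0$. The function $S$ is continuous and nonincreasing on $(0,\infty)$. It is not identically zero: it is strictly decreasing if $\kappa>0$, and equals $-W$ if $\kappa=0$.

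Next we introduce the cone. Let $X$ be the space of radial functions that lie in $L^1(B_R,m)$ for all $R$ and in $L^2_{loc}(\R^n\setminus\{0\})$. For $g\in X$ put
$$
M(r):=m(B_r),\qquad \bar g(r):=\frac1{M(r)}\int_{B_r}g\,dm,\qquad g^\sharp:=\bar g-g,
$$
and define
$$
\cC:=\{g\in X: g^\sharp\geq0\mbox{ a.e.}\}.
$$
Adding a constant to $g$ does not change $g^\sharp$. Differentiation gives $d\bar g=-g^\sharp\,dM/M$, so $g\in\cC$ exactly when $\bar g$ is nonincreasing. For $0<a\leq b$ we obtain
\begin{align}\label{ell}
\bar g(a)-g(b)=\ell_{a,b}(g^\sharp),\qquad\mbox{where}\quad \ell_{a,b}(z):=z(b)+\int_a^bz\,\frac{dM}M.
\end{align}
Likewise $d(M\bar f\bar g)=(fg-f^\sharp g^\sharp)\,dM$, so that
\begin{align}\label{helmert}
\int_{B_b\setminus B_a}fg\,dm=\int_{B_b\setminus B_a}f^\sharp g^\sharp\,dm+\big(M\bar f\bar g\big)(b)-\big(M\bar f\bar g\big)(a),\qquad f,g\in X.
\end{align}
If $g\in\cD$, then $M(a)\bar g(a)^2\leq\int_{B_a}g^2\,dm\to0$ as $a\to0$. Hence $g^\sharp\in L^2(B_b,m)$, and for $f,g\in\cD$ identity \eqref{helmert} holds with $a=0$ and without the last term.

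\begin{lem}\label{cov}
Let $g\in\cC\cap\cD$.
\begin{itemize}
\item[(i)] $\Gamma(f,g)\geq0$ for every $f\in\cC\cap\cD$.
\item[(ii)] Let $F\not\equiv0$ be continuous and nonincreasing on $(0,\infty)$, with $|F|\leq C(1+V+u^{p-2})$ and $\int Fu^2\,dx=0$. If $g$ is not constant, then $\int Fgu^2\,dx>0$.
\end{itemize}
\end{lem}

\begin{proof}
(i) We have
$$
\mu(\R^n)\,\Gamma(f,g)=\int d\mu(y)\int_{B_{|y|}}(f(x)-f(y))(g(x)-g(y))\,u(x)^q\,dm(x).
$$
Let $b=|y|$. Since $u^q$ is decreasing, the layer cake formula writes the inner integral as a superposition, over radii $a\leq b$, of the quantities
$$
\int_{B_a}(f-f(b))(g-g(b))\,dm=\int_{B_a}f^\sharp g^\sharp\,dm+M(a)\,\ell_{a,b}(f^\sharp)\,\ell_{a,b}(g^\sharp)\geq0.
$$
Here we used \eqref{helmert} and \eqref{ell}.

(ii) The function $F$ takes both signs. Let $R$ be its first zero. Subtracting a constant from $g$, we may assume $\bar g(R)=0$. Then $\bar g\geq0$ on $(0,R]$, and $g\leq\bar g\leq0$ on $[R,\infty)$. Thus $\int_{|x|>R}Fgu^2\,dx\geq0$. On $(0,R]$ the function $Fu$ decreases strictly to zero, so by Fubini's theorem
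$$
\int_{B_R}Fgu^2\,dx=\int_0^RM(a)\bar g(a)\,d(-Fu)(a)\geq0.
$$
Suppose both integrals vanish. Then $\bar g=0$ on $(0,R]$. Moreover $g=0$ a.e.\ for large $r$, where $F<0$. Hence $\bar g=0$ for large $r$, and $\bar g\equiv0$ by monotonicity. This means $g=0$.
\end{proof}

The following inequality is the reason for the choice of $\cC$.

\begin{lem}\label{main}
Let $g\in\cD$ and $f,h\in\cC$ satisfy $f^\sharp h^\sharp=(g^\sharp)^2$. Assume that $f=h$, or that the integral defining $\cE(f,h)$ converges absolutely. Then $\cE(f,h)\leq\cE(g)$.
\end{lem}

\begin{proof}
For $0<a<b=|y|$, let $k(a,b)$ be the mean of $K(\cdot,y)$ over the sphere $\{|x|=a\}$. Since
$$
\Delta|x|^{-n-2s}=(n+2s)(2s+2)|x|^{-n-2s-2}>0\qquad(x\neq0),
$$
the function $K(\cdot,y)$ is subharmonic in $B_b$. Hence $k(a,b)$ is nondecreasing in $a$, and each set $\{a\in(0,b):k(a,b)>t\}$ is an interval $(a(t,b),b)$. By the theorems of Tonelli and Fubini,
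\begin{align}\label{layer}
\cE(f,h)=\int dm(y)\int_0^\infty E_{a(t,|y|),|y|}(f,h)\,dt,
\end{align}
where
$$
E_{a,b}(f,h):=\int_{B_b\setminus B_a}(f-f(b))(h-h(b))\,dm.
$$
The same formula holds for $\cE(g)$. For $a>0$, \eqref{helmert} and \eqref{ell} give
$$
E_{a,b}(f,h)=\int_{B_b\setminus B_a}f^\sharp h^\sharp\,dm+M(b)f^\sharp(b)h^\sharp(b)-M(a)\,\ell_{a,b}(f^\sharp)\,\ell_{a,b}(h^\sharp).
$$
The first two terms are unchanged when $(f,h)$ is replaced by $(g,g)$. The functional $\ell_{a,b}$ is integration against a positive measure, so the Cauchy--Schwarz inequality gives $\ell_{a,b}(g^\sharp)^2\leq\ell_{a,b}(f^\sharp)\ell_{a,b}(h^\sharp)$. Therefore $E_{a,b}(f,h)\leq E_{a,b}(g,g)$. This extends to $a=0$ by monotone or dominated convergence. Insert it into \eqref{layer}.
\end{proof}

\begin{lem}\label{split}
Every $g\in\cD$ can be written as $g=g_1-g_2$ with $g_1,g_2\in\cC\cap\cD$ and
$$
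g_1^\sharp=(g^\sharp)_+,\qquad g_2^\sharp=(g^\sharp)_-,\qquad \cE(g_1,g_2)\leq0\leq\Gamma(g_1,g_2).
$$
\end{lem}

\begin{proof}
Let $z:=|g^\sharp|$, $G(r):=\int_r^1z\,dM/M$ and $g_*:=G-z$. Since $z\in L^2(B_1,m)$, we have $|G|\leq CM^{-1/2}$ near the origin. Hence $g_*\in X$, and $MG\to0$ as $r\to0$. From $d(MG)=g_*\,dM$ we get $\bar g_*=G$, that is, $g_*^\sharp=z$. Lemma \ref{main} gives $\cE(g_*)\leq\cE(g)$, and so $g_*\in\cD$ by Lemma \ref{gsr}.

Put $g_1:=(g_*+g)/2$ and $g_2:=(g_*-g)/2$. Then $4\cE(g_1,g_2)=\cE(g_*)-\cE(g)\leq0$, and Lemma \ref{cov}(i) gives the last inequality.
\end{proof}

We can now place the generator of dilations in the cone.

\begin{lem}\label{theta}
The function $-\theta=x\cdot\nabla u/u$ belongs to $\cC$.
\end{lem}

\begin{proof}
Let $U(r):=M(r)/|B_r|>u(r)$. By \eqref{parts} and direct differentiation,
\begin{align}\label{U}
\bar\theta=n\Big(1-\frac uU\Big)=-\frac{rU'}U\in(0,n),\qquad \frac{dM}M=\frac{nu}U\,\frac{dr}r\leq n\,\frac{dr}r.
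\end{align}
Write $-\theta=g_1-g$ as in Lemma \ref{split}. Then $g\in\cC\cap\cD$ and
$$
z:=g^\sharp=(\bar\theta-\theta)_+,\qquad 0\leq z\leq\bar\theta<n.
$$
We have to show that $g$ is constant. From $\cE(g_1,g)\leq0$ and \eqref{key},
\begin{align}\label{step0}
\cE(g)\leq-\cE(-\theta,g)=-(p-2)\Gamma(-\theta,g)-\int Sgu^2\,dx.
\end{align}

\emph{Step 1: $\Gamma(-\theta,g)\geq-\int z^2\,d\mu$.}
We have $\Gamma(-\theta,g)=\int\psi g\,dm$ with $\psi:=(\frac np-\theta)u^q\in X$. By \eqref{parts} and \eqref{U},
$$
M\bar\psi=\frac np|B_r|u^p,\qquad \bar\psi=\frac{n-\bar\theta}p\,u^q,\qquad \psi^\sharp=\Big(\theta-\frac{\bar\theta}p\Big)u^q\geq(\theta-\bar\theta)u^q.
$$
Thus $\psi^\sharp z\geq-u^qz^2$. Apply \eqref{helmert} to $\psi$ and $g$. Since $z<n$, \eqref{U} gives $|\bar g(r)|\leq C(1+|\log r|)$, so the boundary terms are bounded by $Cr^nu^p(1+|\log r|)$. Because $\int_0^\infty r^nu^p\,dr/r<\infty$, they tend to zero along suitable sequences $a\to0$ and $b\to\infty$. This proves Step 1.

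\emph{Step 2: $\cE(g)\geq(p-2)\int z^2\,d\mu$.}
We shall apply Lemma \ref{main} with $f:=-1/u$. This function satisfies $\bar f=-1/U$, and hence
$$
f^\sharp=\frac1u-\frac1U=\frac{\bar\theta}{nu}>0.
$$
Define
$$
\eta:=\frac{z^2}{f^\sharp}=n\,\frac{(uz)^2}{u\bar\theta},\qquad G(r):=\int_r^\infty\eta\,\frac{dM}M,\qquad h:=G-\eta,
$$
and note that $0\leq\eta\leq nu\bar\theta\leq n^2u$.

We first check that $h\in\Sigma_s$. We have $U=n\int_0^1u(t\,\cdot)t^{n-1}dt$ and $\|u(t\,\cdot)\|_{H^s}\leq t^{-n/2}\|u\|_{H^s}$ for $t\leq1$, so $U\in H^s$. By \eqref{quot}, $u\bar\theta=n(u-u^2/U)\in\Sigma_s$. Hence $uz=(u\bar\theta+\zeta)_+\in\Sigma_s$, and \eqref{quot} gives $\eta\in\Sigma_s$. Next, by \eqref{U},
$$
0\leq-G'\leq n^2u\bar\theta/r\leq-n^2U',\qquad 0\leq G(r)\leq n^3\int_1^\infty u(tr)\,\frac{dt}t.
$$
The first bound gives $|G(x)-G(y)|\leq n^2|U(x)-U(y)|$, so $[G,G]<\infty$. As $V$ is nondecreasing,
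$$
\|(1+V)^{1/2}u(t\,\cdot)\|_2\leq t^{-n/2}\|(1+V)^{1/2}u\|_2\qquad(t\geq1),
$$
so the second bound gives $(1+V)^{1/2}G\in L^2$. Thus $G,h\in\Sigma_s$.

Since $d(MG)=h\,dM$ and $M(r)G(r)\leq\int_{B_r}G\,dm\to0$ as $r\to0$, we have $\bar h=G$ and $h^\sharp=\eta$. So $f,h\in\cC$ and $f^\sharp h^\sharp=z^2$. Moreover $u(x)u(y)(f(x)-f(y))=u(x)-u(y)$, so $\cE(f,h)$ converges absolutely and equals $[u,h]$. Put $F:=u^{p-2}-\omega-V$. Lemma \ref{main}, equation \eqref{equ} and Fubini's theorem give
$$
\cE(g)\geq[u,h]=\int F\,(G-\eta)\,dm=\int F^\sharp\eta\,dm.
$$
Finally, $\bar V\leq V$, and $t^q-t\tau^{q-1}\geq(q-1)\tau^{q-1}(t-\tau)$ for $t,\tau>0$ by convexity. Therefore
\begin{align*}
F^\sharp(r)&\geq\frac1{M(r)}\int_{B_r}\big(u^q-u\,u(r)^{q-1}\big)\,dx\\
&\geq(p-2)u(r)^{q-1}\Big(1-\frac{u(r)}{U(r)}\Big)=(p-2)u(r)^qf^\sharp(r).
\end{align*}
Hence $F^\sharp\eta\geq(p-2)u^qz^2$, which proves Step 2.

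Inserting both steps into \eqref{step0}, we find $\int Sgu^2\,dx\leq0$. By \eqref{poh} and Lemma \ref{cov}(ii), $g$ is constant.
\end{proof}

\begin{lem}\label{gap}
The number $\Lambda:=\inf\{\cE(g):g\in\cD,\ \Gamma(g)=1\}$ satisfies $\Lambda>p-2$. Consequently $\cQ\geq0$ on $\cD$, and
\begin{align}\label{gapineq}
q\int u^{p-2}\varphi^2\,dx\leq\frac q{1+\Lambda}\|\varphi\|^2,\qquad \frac q{1+\Lambda}<1,
\end{align}
for all radial $\varphi\in\Sigma_s$ with $(\varphi,u)=0$.
\end{lem}

\begin{proof}
Both $\cE$ and $\Gamma$ ignore constants, so we may impose $\int g\,d\mu=0$, which means $(ug,u)=0$. By \eqref{gs}, $1+\Lambda$ is then the infimum of $\|\varphi\|^2$ over radial $\varphi$ with $(\varphi,u)=0$ and $\int u^{p-2}\varphi^2=1$. This gives the first inequality in \eqref{gapineq}. By compactness of the form $\int u^{p-2}\varphi^2$, there is a minimizer $g$.

Split $g=g_1-g_2$ by Lemma \ref{split} and let $g_*:=g_1+g_2\in\cC\cap\cD$. Then $\cE(g_*)\leq\Lambda$ and $\Gamma(g_*)\geq1$. So $g_*$ is not constant, and the nonnegative form $\cE-\Lambda\Gamma$ vanishes at $g_*$. It follows that $\cE(\cdot,g_*)=\Lambda\Gamma(\cdot,g_*)$ on $\cD$. Now \eqref{key} and Lemma \ref{cov}(ii) give
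$$
\big(\Lambda-(p-2)\big)\,\Gamma(-\theta,g_*)=\int Sg_*u^2\,dx>0.
$$
By Lemmas \ref{theta} and \ref{cov}(i), $\Gamma(-\theta,g_*)\geq0$. Hence $\Lambda>p-2$.
\end{proof}

Let $A\varphi:=qH^{-1}(u^{p-2}\varphi)$. This is a compact, nonnegative, self-adjoint operator on $\Sigma_s$, with $Au=qu$ and $\langle\cL_+\varphi,\psi\rangle=((1-A)\varphi,\psi)$. Put $Z:=\{0\}$ if $V\not\equiv0$, and $Z:=\operatorname{span}\{\partial_1u,\dots,\partial_nu\}$ if $V\equiv0$. In the latter case $p<2_s^*$, and positive $H^s$ solutions belong to $H^{2s+1}$ by \cite[Proposition 3.1]{FLS}. Differentiating \eqref{equ} then shows $Z\subset\ker\cL_+$.

\begin{lem}\label{nondeg}
The operator $\cL_+$ has Morse index one, and $\ker\cL_+=Z$.
\end{lem}

\begin{proof}
Let $\Pi:=\{x_1>0\}$. For $t>0$ put $v_t(x):=(u(x-te_1)-u(x+te_1))/(2t)$. This function is odd, is nonnegative in $\Pi$, and tends to $v:=-\partial_1u$ a.e.\ as $t\to0$. It solves $(-\Delta)^sv_t+P_tv_t=d_t$, where
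\begin{align*}
P_t&:=\omega+V(x-te_1)-\frac{u(x-te_1)^q-u(x+te_1)^q}{u(x-te_1)-u(x+te_1)},\\
d_t&:=\frac{V(x+te_1)-V(x-te_1)}{2t}\,u(x+te_1).
\end{align*}
Locally uniformly in $\Pi$ we have $P_t\to P:=\omega+V-qu^{p-2}$ and $d_t\to u\,\partial_1V\geq0$. Apply \eqref{picone2} to $v_t$ and let $t\to0$. Dominated convergence and Fatou's lemma give, for $\varphi\in C_c^\infty(\Pi)$,
$$
\cB(\varphi)+\int_\Pi\frac{Pv}{v+\eps}\,\varphi^2\,dx\geq\int_\Pi\frac{u\,\partial_1V}{v+\eps}\,\varphi^2\,dx+\cR(v+\eps,\varphi).
$$
Since $v\not\equiv0$, Lemma \ref{mp}(i) shows that $v>0$ a.e.\ in $\Pi$. Letting $\eps\to0$, we obtain for the odd extension of $\varphi$
$$
\frac12\langle\cL_+\varphi,\varphi\rangle\geq\int_\Pi\frac{u\,\partial_1V}v\,\varphi^2\,dx+\cR(v,\varphi).
$$
Such extensions are dense among the odd elements of $\Sigma_s$, because an odd test function can be cut off near $\partial\Pi$ with a small error in $H^1$. By Fatou's lemma, the inequality holds for all odd $\varphi\in\Sigma_s$. So an odd $\varphi$ with $\langle\cL_+\varphi,\varphi\rangle\leq0$ is a multiple of $\partial_1u$, and it vanishes unless $V\equiv0$. In either case $\varphi\in Z$. By rotation, the same holds for every hyperplane through the origin.

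Now let $\varphi$ be an eigenfunction of $A$ with eigenvalue at least $1$, orthogonal to $u$ and to $Z$. For each reflection $\sigma$ fixing the origin, $\varphi-\varphi^\sigma$ is odd and lies in the same eigenspace, so it belongs to $Z$. It is also orthogonal to $Z$, hence zero. Thus $\varphi$ is radial, contrary to \eqref{gapineq}. Therefore $A$ has norm less than $1$ on the orthogonal complement of $\R u\oplus Z$, and the lemma follows.
\end{proof}

It remains to pass from this local information, valid at every positive solution, to uniqueness.

\begin{proof}[Proof of Theorem \ref{thm1}]
Part (ii) is contained in Lemmas \ref{symmetry} and \ref{nondeg}. To prove (i), suppose first that $p<2_s^*$. Let $\cM$ be the set of nonnegative, radial, nonincreasing $w\in\Sigma_s$ with $\|w\|=1$. It is closed and path connected in $\Sigma_s$. It is relatively compact in $L^p$, by Rellich's theorem and the bound $w(r)\leq Cr^{-n/2}$. Define
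$$
N(w):=\|H^{-1}(|w|^{p-2}w)\|,\qquad T(w):=N(w)^{-1}H^{-1}(|w|^{p-2}w).
$$
The map $T:L^p\setminus\{0\}\to\Sigma_s$ is of class $C^1$, and $T(\cM)\subset\cM$ by Lemma \ref{mp}. If $w\in\cM$ is a fixed point, then $u=N(w)^{-1/(p-2)}w$ is a positive solution. Conversely, by Lemma \ref{symmetry}, each centered positive solution $u$ arises in this way from $w=u/\|u\|$. So we must show that $T$ has exactly one fixed point in $\cM$.

Every fixed point attracts a neighborhood. Indeed, at $w=u/\|u\|$ the derivative $T'(w)$ is the operator $A$ followed by the orthogonal projection onto $\{u\}^\perp$. By \eqref{gapineq}, its norm on radial functions is less than $1$.

Every orbit converges. Indeed, let $w\in\cM$. Then $\int w^q\varphi=N(w)(T(w),\varphi)$ for $\varphi\in\Sigma_s$. In particular $N(w)\geq\|w\|_p^p$, and by convexity
$$
\|T(w)\|_p^p-\|w\|_p^p\geq p\int w^q(T(w)-w)\,dx=\frac p2N(w)\|T(w)-w\|^2.
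$$
Along an orbit $w_{k+1}=T(w_k)$, the bounded sequence $\|w_k\|_p$ is therefore nondecreasing, and $\|w_{k+1}-w_k\|\to0$. A subsequence converges in $L^p$ to some $w_\infty\neq0$. Along it $w_{k+1}\to T(w_\infty)$ in $\Sigma_s$, and hence $w_k\to T(w_\infty)$ in $\Sigma_s$. Thus $w_\infty$ is a fixed point in $\cM$. Since it attracts a neighborhood, the whole orbit converges to it.

The basins of attraction of the fixed points are thus nonempty, disjoint, relatively open sets that cover $\cM$. As $\cM$ is connected, there is exactly one fixed point.

Now let $p=2_s^*<\infty$, and suppose $u_1\neq u_2$ are positive solutions. Then $V\not\equiv0$ by \eqref{poh}. Fix $p_0\in(2,p)$ and consider
$$
\Psi(t,w):=w-H^{-1}(w_+^{t-1}),\qquad (t,w)\in[p_0,p]\times\Sigma_s.
$$
Both $\Psi$ and $\partial_w\Psi$ are continuous. To see this, note that a convergent sequence in $\Sigma_s$ has a subsequence that converges a.e.\ and is dominated by some $w^*\in L^{p_0}\cap L^p$. Then apply dominated convergence separately on $\{w^*\leq1\}$ and $\{w^*>1\}$, with the exponents $p_0$ and $p$ respectively.

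By Lemma \ref{nondeg} and the Fredholm alternative, $\partial_w\Psi(p,u_i)$ is invertible for $i=1,2$. For $t<p$ close to $p$, the implicit function theorem gives two distinct nonzero solutions of $Hw=w_+^{t-1}$. They are positive by Lemma \ref{mp}(ii). This contradicts the subcritical case.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

We keep the notation of the previous section. The point is that $\partial_\omega u_\omega/u_\omega$ also lies in the cone $\cC$.

\begin{proof}[Proof of Theorem \ref{thm2}]
Note that $2+4s/n<2_s^*$, so $\kappa>0$. By Lemma \ref{nondeg}, $\cL_+$ is an isomorphism from $\Sigma_s$ onto its dual. The implicit function theorem for $Hw=w_+^q$, together with Theorem \ref{thm1}, shows that $\omega\mapsto u_\omega$ is $C^1$ and that $\dot u:=\partial_\omega u_\omega$ solves $\cL_+\dot u=-u$, where $u=u_\omega$. Let $g:=\dot u/u\in\cD$. By \eqref{gs},
$$
\cE(g,h)-(p-2)\int gh\,d\mu=-\int hu^2\,dx,\qquad h\in\cD.
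$$
Taking $h=1$ gives $(p-2)\int g\,d\mu=\|u\|_2^2$. Therefore
$$
\cQ(g,h)=\int Fhu^2\,dx,\qquad F:=\frac{\|u\|_2^2}{\|u\|_p^p}\,u^{p-2}-1.
$$
The function $F$ satisfies the assumptions of Lemma \ref{cov}(ii). Since $F\not\equiv0$, $g$ is not constant. Split $g=g_1-g_2$ by Lemma \ref{split}. Then $\cQ(g_1,g_2)\leq0$, and Lemma \ref{gap} gives
$$
0\leq\cQ(g_2)=\cQ(g_1,g_2)-\cQ(g,g_2)\leq-\int Fg_2u^2\,dx.
$$
By Lemma \ref{cov}(ii), $g_2$ is constant. Hence $g\in\cC$.

Next, pair \eqref{Lzeta} with $\dot u$. Since $\langle\cL_+\zeta,\dot u\rangle=-\int u\zeta\,dx=\frac n2\|u\|_2^2$ by \eqref{parts}, we get
$$
\int Wgu^2\,dx=\Big(\frac{2s}{p-2}-\frac n2\Big)\|u\|_2^2\geq0.
$$
Let $W_0:=\kappa\|u\|_p^p/\|u\|_2^2>0$. By \eqref{poh}, $\int(W_0-W)u^2\,dx=0$, and $W$ is not constant because $V\not\equiv0$. Lemma \ref{cov}(ii), applied to $W_0-W$, yields
$$
\frac{W_0}2\,\frac d{d\omega}\|u_\omega\|_2^2=W_0\int gu^2\,dx>\int Wgu^2\,dx\geq0.
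$$

Finally, assume $V(r)\to\infty$. Then $\Sigma_s$ embeds compactly into $L^2$, so $\lambda_{1,s}$ is an eigenvalue with an eigenfunction $\varphi_1\geq0$. If $u$ is a positive solution of \eqref{equ} for some $\omega\in\R$, then $(\omega+\lambda_{1,s})\int u\varphi_1=\int u^q\varphi_1>0$. Thus $\omega>-\lambda_{1,s}$ and $u=u_\omega$. By the strict monotonicity just proved, $\|u\|_2$ determines $\omega$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} C.J. Amick, J.F. Toland, \emph{Uniqueness and related analytic properties for the Benjamin--Ono equation --- a nonlinear Neumann problem in the plane}, Acta Math. 167 (1991), 107--126.

\bibitem{BF} L. Brasco, G. Franzina, \emph{Convexity properties of Dirichlet integrals and Picone-type inequalities}, Kodai Math. J. 37 (2014), 769--799.

\bibitem{BHS} A. Brown, P.R. Halmos, A.L. Shields, \emph{Ces\`aro operators}, Acta Sci. Math. (Szeged) 26 (1965), 125--137.

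\bibitem{FW} M.M. Fall, T. Weth, \emph{Nondegeneracy properties and uniqueness of positive solutions to a class of fractional semilinear equations}, arXiv:2310.10577.

\bibitem{FL} R.L. Frank, E. Lenzmann, \emph{Uniqueness of non-linear ground states for fractional Laplacians in $\R$}, Acta Math. 210 (2013), 261--318.

\bibitem{FLS} R.L. Frank, E. Lenzmann, L. Silvestre, \emph{Uniqueness of radial solutions for the fractional Laplacian}, Comm. Pure Appl. Math. 69 (2016), 1671--1726.

\bibitem{FS} R.L. Frank, R. Seiringer, \emph{Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. 255 (2008), 3407--3430.

\bibitem{G} T. Gou, \emph{Uniqueness of ground states to fractional nonlinear elliptic equations with harmonic potential}, arXiv:2208.12068.

\bibitem{HS1} H. Hajaiej, L. Song, \emph{A general and unified method to prove the uniqueness of ground state solutions and the existence/non-existence, and multiplicity of normalized solutions with applications to various NLS}, arXiv:2208.11862.

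\bibitem{HS2} H. Hajaiej, L. Song, \emph{Comment on the uniqueness of the ground state solutions of a fractional NLS with a harmonic potential}, arXiv:2209.05389.

\bibitem{HS3} H. Hajaiej, L. Song, \emph{Uniqueness of normalized ground states for NLS models}, arXiv:2302.09681.

\bibitem{HO1} M. Hirose, M. Ohta, \emph{Structure of positive radial solutions to scalar field equations with harmonic potential}, J. Differential Equations 178 (2002), 519--540.

\bibitem{HO2} M. Hirose, M. Ohta, \emph{Uniqueness of positive solutions to scalar field equations with harmonic potential}, Funkcial. Ekvac. 50 (2007), 67--100.

\bibitem{JW} S. Jarohs, T. Weth, \emph{Symmetry via antisymmetric maximum principles in nonlocal problems of variable order}, Ann. Mat. Pura Appl. 195 (2016), 273--291.

\bibitem{JZZ} Y. Jiang, X. Zeng, H.S. Zhou, \emph{Uniqueness and nondegeneracy of positive solutions for a class of fractional Schr\"odinger equations in $\R$}, arXiv:2611.20376.

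\bibitem{PS} D.E. Pelinovsky, Yu.A. Stepanyants, \emph{Convergence of Petviashvili's iteration method for numerical approximation of stationary solutions of nonlinear wave equations}, SIAM J. Numer. Anal. 42 (2004), 1110--1127.

\bibitem{SS} M. Stanislavova, A.G. Stefanov, \emph{Ground states for the nonlinear Schr\"odinger equation under a general trapping potential}, J. Evol. Equ. 21 (2021), 671--697.

\end{thebibliography}

\end{document}
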